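\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Ex}{Example}

\newcommand{\A}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\De}{{\mathbb D}}
\newcommand{\Pn}{{{\mathbb P}^n}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\RE}{{\mathbb R}}
\newcommand{\Ce}{{\mathbb C}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\hreg}{{\h^*_{reg}}}
\newcommand{\hun}{{\widetilde{\h^*_{reg}}}}
\newcommand{\Stab}{\operatorname{Stab}}
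\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lk}{\operatorname{Lk}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[A retract of the stability manifold of a slice]{Stability conditions for Slodowy slices: the K\"ahler moduli space as a holomorphic retract}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the Springer resolution of the Slodowy slice at a non-regular nilpotent element of a complex simple Lie algebra. Anno, Bezrukavnikov and Mirkovi\'c constructed stability conditions on $X$ whose parameter lies near the real part of the dual Cartan algebra.

We show that the whole universal covering of the complement to the affine coroot hyperplanes embeds into the stability manifold as a closed complex submanifold, with exponential central charge. Moreover, it is a holomorphic retract of the component containing it, equivariantly for the affine braid group. (For the few slices where $H^2(X)$ is larger than the Cartan algebra, the component is taken subject to a linear condition on the central charge.) The retraction comes from transporting an arbitrary stability condition from the center of the slice to nearby points.
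\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims, both concerning the category $\CC$ of complexes of coherent sheaves on a resolved Slodowy slice $X$ which are supported on the Springer fiber.

The first is to complete the main theorem of Anno, Bezrukavnikov and Mirkovi\'c \cite[Theorem 1]{ABM}. That theorem gives a map to $\Stab(\CC)$, equivariant for the affine braid group $B_{aff}$, from a covering of a proper subset of the complement $\hreg$ to the affine coroot hyperplanes. Its central charge is not holomorphic, and the covering is far from universal. The authors ask for an explicit subset of $\Stab(\CC)$ which is the universal covering of a domain with fundamental group $B_{aff}$, and they leave open the injectivity of their map \cite[Remarks 2, 3]{ABM}. Parts (1) and (2) of Theorem \ref{thm1}, together with Theorem \ref{thm2}, settle both questions for all simple Lie algebras and all non-regular nilpotents.

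The second aim is to relate this submanifold to the rest of the stability manifold, whose dimension is in general much larger. Part (3) of Theorem \ref{thm1} says that \emph{every} stability condition in the ambient component has a complexified K\"ahler class. This class avoids the affine coroot hyperplanes and has a canonical lift to the universal covering. So the submanifold, which is the expected stringy K\"ahler moduli space of $X$, is a holomorphic retract of the component.

When $X$ is a surface, Bridgeland \cite{Br2} showed that a component of $\Stab(\CC)$ covers a hyperplane complement, and Ishii, Ueda and Uehara \cite{IUU} proved that the covering is universal in type $A$. Brav and Thomas \cite{BT} proved the corresponding faithfulness statement for the finite braid groups of type $ADE$; see \cite{K3} for recent work on contractibility for K3 categories. Our concern is with slices of arbitrary dimension. An analogue of the theorem of \cite{ABM} for subquotients of category $\OO$ is due to Nandakumar \cite{Na}.

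The proof borrows several ideas. The submanifold is obtained by combining localization in positive characteristic \cite{BMR} with Li's stability conditions on projective space \cite{Li}, available over any field by \cite{LL}. We induce stability conditions as those papers do, by the method of Polishchuk \cite{Po}. The retraction rests on Langton's modifications \cite{La}, used for stability conditions in \cite{BLM}. It goes from the special point to a generic one, whereas the base change theorem of Fushimi \cite{Fu} compares categories supported at the same closed point. For injectivity we study extremal cohomology of a braid, as in \cite{BT}, by means of polytopes of the kind studied in \cite{BKT}. The use of a height function was suggested by \cite{OAI}, although no result of that paper is needed.

We do not determine the fibers of the retraction. In particular, we do not prove that the ambient component is contractible when $\dim X>2$.

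\section{The stability manifold of a resolved slice}

Fix a simple Lie algebra $\g$ over $\Ce$ with flag variety $\BB$, and a non-regular nilpotent $e\in\g$. Let $Y$ be the intersection of the Slodowy slice at $e$ with the nilpotent cone. Let $X\supset\BB_e$ be the preimages of $Y$ and $e$ in $T^*\BB$, and put $\CC=D^b_{\BB_e}(Coh\,X)$. We write $\Lambda\subset\h^*_\RE\subset\h^*$ for the weight lattice and its real and complex spans, and $C^+$ for the open dominant chamber.

\subsection{Braids, alcoves and $t$-structures}
Let $S\subset W_{aff}$ be the set of reflections in the walls of the fundamental alcove $A_0$. For $s\in S$ let $\al_s$ be the affine coroot which vanishes on that wall and is positive on $A_0$. The group $B_{aff}=\pi_1(\hreg/W_{aff})$ is the Artin group of $(W_{aff},S)$ \cite{vdL}. Let $B^+$ be its positive monoid and $\tilde w\in B^+$ the reduced lift of $w$. For $J\subsetneq S$ we have a finite Coxeter group $W_J$ with longest element $w_J$, and its Artin group and monoid $B_J\supset B_J^+$. Put $\Delta_J=\tilde w_J$.

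Fix a lift $\tilde A_0$ of $A_0$ to the universal covering $\hun$. We orient the generators clockwise: $\tilde s\tilde A_0$ is reached from $\tilde A_0$ by passing the wall on the side $\Im\al_s<0$. For an alcove $A$, let $\tilde A=b_A\tilde A_0$ be the lift reached through $\h^*_\RE-\ii\,C^+$. Thus $b_A$ is a product of generators along a gallery, with exponent $+1$ for downward steps and $-1$ for upward ones.

For $E\in\CC$ let $d_E$ be the polynomial on $\h^*$ with $d_E(\la)=\chi(E\otimes\OO(\la))$ for $\la\in\Lambda$. We use the following known facts.

\begin{itemize}
\item[(A)] \cite{BM,BR} A tilting bundle gives $D^b(Coh\,X)\cong D^b(R\text{-mod})$, where $R$ has finite global dimension and is finite and torsion free over $\OO(Y)$. This defines a $t$-structure on $\CC$, whose heart $\A$ consists of the finite dimensional modules supported at $e$. The group $B_{aff}$ acts by $\OO(\g)$-linear integral functors, compatibly with flat base change. The $t$-structure attached to an alcove $A$ has heart $\A_A=b_A(\A)$.

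\item[(B)] \cite[Lemma 1, Proposition 1]{ABM} We have $d_{\tilde sE}=d_E\circ s$, and $d_M>0$ on $A$ for $0\neq M\in\A_A$.

\item[(C)] \cite[Proposition 1]{ABM} Let $\A_s\subset\A$ be the Serre subcategory of objects whose polynomial vanishes on the wall $\al_s=0$, and let $L\in\A$ be simple. If $L\in\A_s$ then $\tilde s^{\pm1}L\cong L[\pm1]$. Otherwise $\tilde s^{\pm1}L\in\A$; one of its composition factors is $L$ and the others lie in $\A_s$.

\item[(D)] There is a morphism of kernels $\epsilon_s:\tilde s\to\mathrm{Id}$ which is an isomorphism over the regular locus of $Y$. Indeed, for a finite simple reflection the kernel is the structure sheaf of a subscheme of $T^*\BB\times_\g T^*\BB$ containing the diagonal \cite{BR}. The remaining generator is conjugate to one of these in the extended affine braid group \cite[\S2.1]{BM}.
\end{itemize}

\subsection{Stability conditions and the exponential map}
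All stability conditions are assumed to have the support property; for $\Stab(\CC)$ the lattice is $K^0(\CC)$. We write $Z_\sigma$, $\PP_\sigma$, $\phi^\pm_\sigma$, $m_\sigma$ for the central charge, slicing, extremal phases and mass. Mass is subadditive in exact triangles \cite{Ik,HLR}. Bridgeland's distance between $\sigma$ and $\sigma'$ is the supremum of $|\phi^\pm_\sigma-\phi^\pm_{\sigma'}|$ and $|\log(m_\sigma/m_{\sigma'})|$ over nonzero objects. We need two standard facts \cite{Br1,Ba}.

\begin{itemize}
\item[(S1)] The map $\sigma\mapsto Z_\sigma$ is a local homeomorphism of Hausdorff spaces. So a lift over a connected space is determined by one value, and lifts of paths depend continuously on parameters when they exist. Stability of an object is an open condition, and semistability is a closed one.

\item[(S2)] There are absolute constants $\varepsilon_0,\kappa_0>0$ with the following property. If $|Z'(E)-Z_\sigma(E)|\le\varepsilon|Z_\sigma(E)|$ for all semistable $E$, where $\varepsilon\le\varepsilon_0$, then the segment from $Z_\sigma$ to $Z'$ lifts to a path within distance $\kappa_0\varepsilon$ of $\sigma$. In particular, a path along which $|\dot Z_t(E)|\le f(t)|Z_t(E)|$ for semistable $E$, with $f$ continuous, has length at most $\kappa_0\int f$.
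\end{itemize}

Let $U_A$ be the convex open set of central charges $Z$ with $\Re Z(L)>0$ for all simple $L\in\A_A$. For $Z\in U_A$ there is a unique stability condition $\sigma_A(Z)$ with central charge $Z$ and $\A_A\subset\PP((-\frac12,\frac12))$. We call it \emph{standard}. Its mass is comparable to the total length of cohomology. Hence a bound on the distance to it gives a bound on the constant in the support property.

The Riemann--Roch map identifies $K^0(\CC)\otimes\Ce$ with $H_*(\BB_e)$ \cite[\S7]{BMR}. So a central charge is a cohomology class
$$Z=\theta_0+\theta_2+\theta_4+\cdots,\qquad \theta_j\in H^j(\BB_e)=H^j(X).$$
For $z\in\h^*=H^2(\BB)$ the class $\exp(z)$ is the central charge $E\mapsto d_E(z)$. The map $\h^*\to H^2(X)$ is injective (see Lemma \ref{subreg}). It is bijective if $\g$ is simply laced, and in general outside a short list of cases \cite[Theorem 1.3]{LNSS}.

Let $\Stab^\circ(\CC)$ be the connected component of $\{\sigma\in\Stab(\CC)\mid\theta_2\in\h^*\}$ which contains the points $\sigma_{A_0}(\exp x)$, $x\in A_0$. Outside the listed cases the condition on $\theta_2$ is vacuous, and this is a full component of $\Stab(\CC)$. The condition is $B_{aff}$-invariant, because the action on $K^0(\CC)\otimes\Ce$ preserves the kernel of $E\mapsto d_E$ and the filtration by dimension of support.

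\subsection{The main results}

\begin{Thm}\label{thm1}
Let $e$ be any non-regular nilpotent element of a simple Lie algebra.
\begin{enumerate}
\item There is a unique continuous map $\iota:\hun\to\Stab(\CC)$ which lifts $z\mapsto\exp(z)$ and equals $\sigma_A(\exp x)$ on $\tilde A$ for every alcove $A$. It is holomorphic and $B_{aff}$-equivariant.

\item The map $\iota$ is a closed embedding. Its image is a connected component of the set of stability conditions with central charge in $\exp(\h^*)$.

\item Every $\sigma\in\Stab^\circ(\CC)$ has $\theta_0\ne0$ and $\theta_2/\theta_0\in\hreg$. The map $\sigma\mapsto\theta_2/\theta_0$ lifts to a $B_{aff}$-equivariant holomorphic submersion
$$\varrho:\Stab^\circ(\CC)\to\hun,\qquad \varrho\circ\iota=\mathrm{id}.$$
\end{enumerate}
\end{Thm}

Part (1) is proved in section \ref{secex}. Parts (2) and (3) are deduced in section \ref{secend} from the construction of section \ref{secgen} and the next statement.

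\begin{Thm}\label{thm2}
An element $b\in B_{aff}$ is right $t$-exact on $\CC$ if and only if $b\in B^+$. In particular, the $B_{aff}$-orbit of the heart $\A$ is free.
\end{Thm}

\begin{Ex}
Let $\g$ be simply laced and $e$ subregular. Then $Z=\theta_0+\theta_2$, and the proof of (3) gives $\Stab^\circ(\CC)\cong\Ce\times\hun$, so the covering of \cite{Br2} is universal. At the other extreme, for $e=0$ and any $\g$, the theorem retracts a component of dimension $|W|$ onto a submanifold of dimension $\operatorname{rank}\g$.
\end{Ex}

\begin{Rem}
By \cite[Remark 3]{ABM}, Theorem \ref{thm2} also shows that the map constructed there is injective. The image of $\iota$ is contractible by \cite{PS}. By (3), the action of $B_{aff}$ on $\Stab^\circ(\CC)$ is free and properly discontinuous, and the quotient has fundamental group $\pi_1(\Stab^\circ(\CC))\rtimes B_{aff}$.
\end{Rem}

\section{Generization of stabilities}\label{secgen}

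\subsection{The category at an arc}
Let $\hat R$ be the completion of $R$ at $e$, and put $\KK=\Ce((u))$. Let $\CC_\KK$ be the derived category of complexes of $\hat R[[u]][u^{-1}]$-modules whose total cohomology is finite dimensional over $\KK$.

A \emph{model} of $E\in\CC_\KK$ is a perfect complex $\EE$ over $\hat R[[u]]$, with cohomology finite over $\Ce[[u]]$, such that $\EE[u^{-1}]\cong E$. The finiteness condition is equivalent to the derived reduction $\EE_0$ modulo $u$ lying in $\CC$. Modules have lattices, and morphisms extend to models after multiplication by a power of $u$, so models always exist. The class $sp[E]=[\EE_0]\in K^0(\CC)$ is independent of the model, since it vanishes for $u$-torsion complexes. Put $d_E=d_{\EE_0}$. As $H^j(\EE)/u$ embeds into $H^j(\EE_0)$, we have
\begin{equation}\label{semi}
0\le d_{H^j(E)}\le d_{H^j(\EE_0)}\quad\text{on }\bar A_0 .
\end{equation}

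Let $\gamma:\operatorname{Spec}\Ce[[u]]\to Y$ be an arc with $\gamma(0)=e$. The objects supported on the graph of $\gamma$ form a direct factor $\CC_\gamma$ of $\CC_\KK$. It is the category of complexes on $X_\KK$ supported on the fiber over the generic point of $\gamma$. It carries an action of $B_{aff}$ compatible with models. Its tautological heart $\A_\gamma$ has finite length and finitely many simple objects. Using a lattice as a model, we see that $d_N>0$ on $A_0$ for $0\ne N\in\A_\gamma$. We define $\Stab(\CC_\gamma)$ using the lattice $sp\,K^0(\CC_\gamma)$.

\begin{Prop}\label{gen}
For $\sigma=(Z,\PP)\in\Stab(\CC)$, let $\PP_\gamma(\phi)\subset\CC_\gamma$ consist of the objects having a model with $\EE_0\in\PP(\phi)$. Then $\sigma_\gamma=(Z\circ sp,\PP_\gamma)$ is a stability condition. The map $\sigma\mapsto\sigma_\gamma$ is continuous and $B_{aff}$-equivariant.
\end{Prop}

\begin{proof}
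It suffices to treat $\CC_\KK$, since a stability condition restricts to a direct factor. The support property and equivariance are clear. For two models, $\Hom(\EE,\EE')/u$ embeds into $\Hom(\EE_0,\EE'_0)$. So Nakayama's lemma gives the required vanishing of morphisms. We will prove:

\smallskip
\emph{If $\EE$ is a model of $E$, then $E$ has a Harder--Narasimhan filtration with phases in $[\phi^-(\EE_0),\phi^+(\EE_0)]$.}
\smallskip

This also shows that $\sigma\mapsto\sigma_\gamma$ does not increase the distance between slicings, which gives continuity.

We may assume that $\EE_0$ is nonzero and not semistable. Let $E'\to\EE_0\to E''$ be the triangle in which $E'$ is the factor of maximal phase $\phi$. We use induction on the triple $(m(\EE_0),\phi,m(E'))$, ordered lexicographically, among models with a fixed lower bound on $\phi^-(\EE_0)$. These triples are well ordered by the support property.

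Represent $E'$ and $E''$ by bounded complexes $P'$, $P''$ of projective $\hat R$-modules, and $\EE_0$ by an upper triangular differential on $P'\oplus P''$. This complex is the sum of a contractible complex and the reduction of a minimal complex for $\EE$. Hence $\EE$ is represented by $(P'\oplus P'')[[u]]$ with a differential
$$\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad c\equiv0\mod u .$$
If $c=u^kc_k+\cdots$, then $c_k$ is a chain map $P'\to P''[1]$. If it is null-homotopic, conjugation by a suitable matrix $\left(\begin{smallmatrix}1&0\\u^kh&1\end{smallmatrix}\right)$ increases $k$. Repeating this, we arrive at one of two cases.

In the first case the process converges to a differential with $c=0$. The triangle then lifts to a triangle of models, and we apply the induction hypothesis to the lift of $E''$, which has smaller mass.

In the second case some $c_k$ is not null-homotopic. Then the differential $\left(\begin{smallmatrix}a&u^kb\\u^{-k}c&d\end{smallmatrix}\right)$ defines another model $\EE^1$ of $E$, with a non-split triangle $E''\to\EE^1_0\to E'$. Its mass is no larger and its phases lie in the same interval. Suppose that $\EE^1_0$ has a factor $E^1$ of phase $\phi$. Since $\Hom(\PP(\phi),E'')=0$, the composition $E^1\to\EE_0^1\to E'$ is a monomorphism in $\PP(\phi)$. It is not an isomorphism, because the triangle does not split. So $m(E^1)<m(E')$. Whether or not such a factor exists, the triple has decreased.
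\end{proof}

\subsection{Regular and subregular arcs}
The variety $Y$ meets the regular and the subregular orbit. The contracting $\Ce^*$-action thus provides arcs whose generic point is regular, and arcs whose generic point is subregular.

\begin{Lem}\label{reg}
The function $\theta_0$ vanishes nowhere on $\Stab(\CC)$. It has a continuous $B_{aff}$-invariant logarithm, equal to $0$ at $\sigma_{A_0}(\exp x)$ for $x\in A_0$.
\end{Lem}

\begin{proof}
Take $\gamma$ regular. Then $\A_\gamma$ has a single simple object $L$. Its specialization is the class of a point, and $B_{aff}$ fixes it by (D). Let $E$ be a $\sigma_\gamma$-stable object, with extremal cohomology in degrees $i\le j$. There is a nonzero composition $E\to L[-j]\to E[i-j]$. Stability forces $i=j$ and makes this map invertible, so $E$ is a shift of $L$. Thus $L$ is stable, and $\log|\theta_0|+\pi\ii\,\phi_{\sigma_\gamma}(L)$ is the required logarithm.
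\end{proof}

\begin{Lem}\label{subreg}
Let $\gamma$ be subregular and $E\in\CC_\gamma$.

a) We have $sp[E]\in H_0(\BB_e)\oplus H_2(\BB_e)$. The polynomials $d_E$ span the space of affine-linear functions on $\h^*$.

b) The polynomials of the cohomology objects of the cone of $\epsilon_s:\tilde sE\to E$ vanish on the wall $\al_s=0$.
\end{Lem}

\begin{proof}
a) A subregular Springer fiber is a curve, and flat limits of sheaves on it have support of dimension at most one. The span of the $d_E$ is $W_{aff}$-stable and contains a nonconstant function. Since $\h$ is an irreducible $W$-module, it contains all affine-linear functions.

b) By \eqref{semi} it suffices to prove this for $E\in\CC$. Let $L\notin\A_s$ be simple, with projective cover $P$ over $\hat R$. By (C), $R\Hom(\tilde sP,L')\cong R\Hom(P,L')$ for each simple $L'$, so $\tilde sP\cong P$. Thus $\epsilon_s$ gives an endomorphism of the torsion free module $P$ over the normal domain $\hat\OO_{Y,e}$. It is invertible in codimension one. So its determinant is a unit, and it is invertible by the Cayley--Hamilton theorem. By naturality, $R\Hom(P,\tilde sE)\to R\Hom(P,E)$ is an isomorphism for all $E$. Hence $L$ does not occur in the cohomology of the cone.
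\end{proof}

\section{Construction of the map $\iota$}\label{secex}

\subsection{A Schwarz lemma}
The following estimate, proved in the manner of Ahlfors, is independent of the category.

\begin{Lem}\label{schwarz}
Let $\sigma_t$ be a continuous family of stability conditions over the disc $|t|\le \delta$. Suppose that each $Z_t(E)$ is a polynomial in $t$ of degree at most $n$. Then every $\sigma_0$-semistable object $E$ satisfies $|\dot Z_0(E)|\le\kappa_n\delta^{-1}|Z_0(E)|$, where $\kappa_n$ depends only on $n$.
\end{Lem}

\begin{proof}
Assume $\delta=1$ and $\dot Z_0\neq 0$. Put
$$a_j=\frac{\partial_t^jZ_t(E)}{j!\,Z_t(E)},\qquad w=\varepsilon(1-|t|^2),\qquad b_j=w^ja_j,\qquad U(t,E)=\sum_{j=1}^n|b_j|^2 .$$
By the support property, $U$ is bounded on the set of pairs $(t,E)$ with $E$ semistable for $\sigma_t$. Choose $\varepsilon$ so that its supremum is $1$. It suffices to bound $\varepsilon$ from below in terms of $n$; we may assume $\varepsilon\le1$.

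For $\eta>0$ consider $U-\eta\log|Z_t(E)|$ on this set of pairs. It attains its supremum. Indeed, along a maximizing sequence $(t_m,E_m)$ the masses are bounded, so we may assume that $[E_m]$ is constant and $t_m\to t$. The Harder--Narasimhan factors of the $E_m$ for $\sigma_t$ have finitely many classes, and the spread of their phases tends to zero. Thus $E_m$ is $\sigma_t$-semistable for large $m$.

The masses of semistable objects are bounded from below, so for small $\eta$ a maximizing pair has $U\ge\frac12$. In particular $|t|<1$. The vector $(a_j)$ of $E$ is a convex combination of those of its stable factors, and these have no larger mass. So we may take $E$ stable. It then remains stable near $t$. As $\log|Z_t(E)|$ is harmonic, we get $\partial\bar\partial U(t,E)\le0$.

On the other hand, $\dot a_j=(j+1)a_{j+1}-a_1a_j$ with $a_{n+1}=0$. Also $|\partial w|\le\varepsilon$ and $|w\,\partial\bar\partial w|\le\varepsilon^2$. Therefore
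$$w^2\,\partial\bar\partial U=\sum_{j=1}^n|(j+1)b_{j+1}-b_1b_j|^2+O_n(\varepsilon).$$
The sum vanishes only if $b_j=b_1^j/j!$ for all $j\le n+1$, that is, only for $b=0$. So it has a positive minimum on $\frac12\le|b|^2\le1$. This bounds $\varepsilon$ from below.
\end{proof}

\subsection{Lifting half-planes}
We need two more results from the literature.

\begin{itemize}
\item[(E)] \cite{BMR}, \cite[\S5.1]{BM}; see the proof of \cite[Proposition 1]{ABM}. Let $k=\bar{\mathbb F}_p$ with $p\gg0$, and let $\CC_k$, $\A_A^k$ be the analogues of $\CC$, $\A_A$. The simple objects of $\A_A$ are defined over $\bar{\mathbb Q}$ and reduce to those of $\A_A^k$. This identifies the Grothendieck groups.

For $\la\in\Lambda$, the crystalline twisted differential operators $D_\la$ on $\BB_k$ form an Azumaya algebra on the Frobenius twist of $T^*\BB_k$. It is split on the formal neighborhood of the Springer fiber, by bundles $\MM_\la=\OO(\la)\otimes_{\OO_\BB}\MM_0$. With $r=\dim\BB$,
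$$\chi(\MM_\la\otimes E)=p^rd_E\big((\la+\rho)/p\big).$$
If $E\in\A_A^k$ and $(\la+\rho)/p\in A$, then $R\Gamma(\MM_\la\otimes E)$ is concentrated in degree zero.

\item[(F)] \cite{Li}, \cite[\S\S4, 5]{LL} Over any algebraically closed field there is a continuous family $\nu_\zeta$, $\Im\zeta<0$, of stability conditions on $D^b(\Pn)$ with central charge $\int e^{\zeta H}\mathrm{ch}$. The phases of $M(1)$ for $\nu_\zeta$ are those of $M$ for $\nu_{\zeta+1}$. The bundle $\OO(a)$ is semistable of phase $\frac n\pi\arg(\zeta+a)\in(-n,0)$.

(We have rescaled and shifted the family of these papers. Semistability is tested after pullback to a power of an elliptic curve, where line bundles are stable.)
\end{itemize}

\begin{Prop}\label{half}
Let $x$ lie in an alcove and let $y\in\overline{C^+}$. Then $Z_t=\exp(x+ty)$ has a continuous lift to $\Stab(\CC)$ over $\Im t<0$, which equals $\sigma_A(Z_t)$ near every real $t_0$ such that $x+t_0y$ lies in an alcove $A$.
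\end{Prop}

\begin{proof}
For such a $t_0$ choose $\delta>0$ with $Z_t\in U_A$ for $|t-t_0|\le\delta$, and call $t_0-\ii\,\delta$ its marked point. Fix $t_0$, and a compact convex set $D$ in the lower half-plane containing the marked points of $0$ and $t_0$. By (S1) it is enough to find a lift over $D$ which is standard, for the respective alcoves, at both marked points.

\smallskip
\emph{Step 1: approximation.} Let $Z^m_t$ be polynomial in $t$ of degree at most $r$ and converge to $Z_t$. Suppose that $Z^m_t$ lifts over $\Im t<-\varepsilon_m$, where $\varepsilon_m\to0$, and that the lift is standard at the marked points. The category may be $\CC$, or some $\CC_k$ depending on $m$.

By Lemma \ref{schwarz} and (S2), over $D$ these lifts stay at a uniformly bounded distance from a standard point. So their support constants are uniformly bounded. For large $m$, (S2) therefore deforms them to lifts of $Z_t$ itself over $D$. The new lifts are standard at the marked points, by convexity of $U_A$, and they are Lipschitz uniformly in $m$.

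Applying this to $Z^m_t=\exp(x+ty_m)$ and rescaling $t$, we reduce to the case where $y$ is a regular dominant integral weight.

\smallskip
\emph{Step 2: induction in characteristic $p$.} Let $f:\BB\to\Pn$ be the embedding given by $\OO(y)$. Choose weights $\la=\la_p$ with $x_p=(\la+\rho)/p\to x$. Let $\RR$ be the restriction of the Azumaya algebra $D_\la$ to the Frobenius twist of $X_k$. The bundle $\MM_\la$ identifies $\CC_k$ with the category of bounded coherent complexes of $\RR$-modules supported on the Springer fiber. Restriction to $\OO_\BB$ followed by $f_*$ gives a functor
$$\Phi:D_{qc}(\RR)\to D_{qc}(\Pn).$$
It is conservative, commutes with sums, and has the left adjoint $\Psi=\RR\otimes^L_{\OO_\BB}Lf^*(-)$.

We describe $\Phi\Psi$. The subvariety $X\subset T^*\BB$ is cut out by a regular sequence of global functions, so $\RR$ has a Koszul resolution by sums of copies of $D_\la$. The $\OO_\BB$-bimodule $D_\la$ is filtered with quotients $S^lT_\BB$. Each $S^lT_\BB$ has a Koszul resolution with terms $S^{l-j}\g\otimes\wedge^j\underline{\mathfrak b}$, where $\underline{\mathfrak b}=\ker(\g\otimes\OO\to T_\BB)$. Finally, resolve each $f_*\wedge^j\underline{\mathfrak b}$ by sums of line bundles $\OO(a)$, beginning with $\OO_\Pn\to f_*\OO_\BB$ when $j=0$. Spreading out from characteristic zero, we may take $|a|\le a_0$ independently of $p\gg0$. Hence $\Phi\Psi(M)$ is built from
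$$M\quad\text{and}\quad M(a)[1],\quad |a|\le a_0,$$
by extensions, sums and non-negative shifts.

By Lemma \ref{schwarz} and (S2) there is $y_0>0$, independent of $p$, such that twisting by these $\OO(a)$ changes $\nu_\zeta$-phases by at most $1$ when $\Im\zeta\le-y_0$. Fix such a $\zeta$ and put $\mathcal U=\PP_{\nu_\zeta}(>\phi)$. Consider the $t$-structures on $D_{qc}(\Pn)$ and $D_{qc}(\RR)$ generated by the sets of compact objects $\mathcal U$ and $\Psi(\mathcal U)$. The first extends the given one on $D^b(\Pn)$. The functor $\Phi$ is left $t$-exact by adjunction, and right $t$-exact by the description of $\Phi\Psi$ (compare \cite[Theorem 2.1.2]{Po}).

Thus the truncations of $E\in\CC_k$ have bounded $\OO_\BB$-coherent cohomology. In particular they are supported over finitely many points of $Y$. A summand supported away from $e$ is orthogonal to $E$, hence zero. So the Harder--Narasimhan filtration of $\Phi(E)$ lifts to $\CC_k$, and $\Phi^{-1}\PP_{\nu_\zeta}$ is a slicing of $\CC_k$.

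Put $\zeta=pt$ and divide the central charge by $p^r$. We obtain a family $\sigma^p_t$, $\Im t\le-y_0/p$. It is continuous for Bridgeland's distance, since $\Phi$ preserves Harder--Narasimhan filtrations. By (E) and Riemann--Roch on $\Pn$, its central charge is
$$Z^p_t=\Big(\frac{1-e^{-\partial_t/p}}{\partial_t/p}\Big)^{n+1}\exp(x_p+ty).$$
This has degree at most $r$ and tends to $Z_t$ as $p\to\infty$.

\smallskip
\emph{Step 3: the marked points.} Suppose that $R\Hom(\OO(a+i),M)$ is concentrated in degree zero for $0\le i\le n$. Then $M$ is a module over the Beilinson algebra. Its finite projective and injective resolutions give
$$\phi^-(M)\ge\min_i\phi(\OO(a+i)),\qquad \phi^+(M)\le n+\max_i\phi(\OO(a+i-n-1)).$$
Take $\zeta=-\ii\,y_0$. By (F), the first bound tends to $0$ as $a\to+\infty$, and the second as $a\to-\infty$. So there is $a_1$, independent of $p$, such that $M\in\PP_{\nu_\zeta}((-\frac12,\frac12))$ whenever $R\Gamma(M(a))$ is concentrated in degree zero for all $|a|\le a_1$.

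Let $x+t_0y\in A$ and $j=\lfloor pt_0\rfloor$. By (E), for large $p$ this applies to $M=\Phi(E)(j)$ for all $E\in\A_A^k$. Hence $\sigma^p_t$ is standard at $t=(j-\ii\,y_0)/p$. It follows that the whole family has the support property for $K^0(\CC_k)$. By (S1) it is standard at the marked point of $t_0$, and likewise at that of $0$. Step 1 now gives uniformly Lipschitz lifts of $Z_t$ over $D$ to $\Stab(\CC_k)$ for all large $p$, standard at the marked points.

\smallskip
\emph{Step 4: return to characteristic zero.} Choose a nonprincipal ultrafilter on the primes. The ultraproduct of the fields $\bar{\mathbb F}_p$ is isomorphic to $\Ce$ over $\bar{\mathbb Q}$. Perfect complexes and their morphisms are given by finitely many coefficients, so we get an exact functor from $\CC$ to the ultraproduct of the categories $\CC_k$. By base change it is bijective on all $\mathrm{Ext}$ groups between simple objects of $\A_A$, hence fully faithful. By induction on length, its image consists of the sequences $(E_p)$ with bounded amplitude and bounded total length of cohomology.

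Fix $t\in D$. Our stability conditions on $\CC_k$ lie at bounded distance from a standard one. So the Harder--Narasimhan factors of such a sequence are bounded in number, amplitude and length. Their classes and phases are therefore constant along the ultrafilter, and they come from $\CC$. Declare $E$ semistable of phase $\phi$ if almost all $E_p$ are. This is a stability condition on $\CC$ with central charge $Z_t$. The support property, the Lipschitz bound, and being standard at the marked points all pass to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}(1)}
Put $\Omega=(\h^*_\RE-\ii\,\overline{C^+})\cap\hreg$. For $z=x-\ii\,y\in\Omega$ choose a real $t_0$ with $x+t_0y$ regular. The segment from $x+t_0y$ to $z$ lies in $\Omega$. By Proposition \ref{half} it lifts to a path starting at the standard point, and the endpoint $\sigma(z)$ does not depend on $t_0$. The same $t_0$ serves for nearby $z$, so $\sigma(z)$ is continuous by (S1).

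The set $\Omega$ is star-shaped. So it has a lift $\tilde\Omega\subset\hun$ containing $\tilde A_0$, and this lift contains every $\tilde A$. The translates of $\tilde\Omega$ form a locally finite closed cover. Define $\iota(b\tilde z)=b\,\sigma(z)$ for $\tilde z\in\tilde\Omega$.

To see that this is well defined, let $b\tilde z=\tilde z'$ with both points in $\tilde\Omega$. Since $\overline{C^+}$ is a fundamental domain for $W$, the linear part of $b$ fixes $y$. So $b$ carries the lifted segment ending at $\tilde z$ to one ending at $\tilde z'$. At the real ends we have $b\tilde A=\tilde A'$ for some alcoves $A$, $A'$. Thus $bb_A=b_{A'}$ and $b(\A_A)=\A_{A'}$. By (S1), $b\,\sigma(z)=\sigma(z')$.

Hence $\iota$ is continuous and equivariant. It is holomorphic because its central charge is, and it is unique by (S1). \qed

\section{Proof of Theorem \ref{thm2}}

Fix a subregular arc $\gamma$ and write $\DD=\CC_\gamma$, $\HH=\A_\gamma$. By (C), positive braids are right $t$-exact on $\CC$. By \eqref{semi}, a braid which is right $t$-exact on $\CC$ is so on $\DD$. It therefore suffices to prove the following.

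\begin{Prop}\label{pos}
A braid which is right $t$-exact on $\DD$ lies in $B^+$.
\end{Prop}

\subsection{Convexity property}
Composing $\iota$ with generization gives an equivariant map $\iota_\gamma:\hun\to\Stab(\DD)$, with $\PP(0)=\HH$ on $\tilde A_0$. For $J\subsetneq S$ let $\HH_J\subset\HH$ be the Serre subcategory of those $N$ for which $d_N$ vanishes on the face $\{\al_s=0,\ s\in J\}$ of $A_0$. Put $F_wN=H^0(\tilde wN)$; this is a right exact functor on $\HH$.

\begin{Lem}\label{conv}
a) For $L\in\HH$ simple and $w\in W_{aff}$, the object $\tilde w^{\pm1}L$ lies in $\HH$ or in $\HH[\pm1]$. For $w=w_J$ the second case occurs exactly when $L\in\HH_J$.

b) For $N\in\HH$, $w\in W_J$ and $x\in\bar A_0$,
$$d_{F_wN}(x)=\max\{d_{N/M}(w^{-1}x)\mid M\subset N,\ M\in\HH_J\}.$$

c) The map $\epsilon_s:F_sF_sN\to F_sN$ is surjective.

d) Each $\HH_s$ is nonzero. Each simple object of $\HH_J$ lies in $\HH_s$ for some $s\in J$.

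e) For $E\in\DD^{\le0}$, we have $\Delta_J^{-1}E\in\DD^{\le0}$ if and only if $\Hom(E,\HH_s)=0$ for all $s\in J$.
\end{Lem}

\begin{proof}
a) Take a generic $x\in A_0$. As $t$ goes from $0$ to $1$ through the upper half-plane, the path $x+t(wx-x)$ lifts to a path from $\tilde A_0$ to $\tilde w\tilde A_0$. All $d_E$ are affine-linear, so the central charges for $\Im t>0$ differ by elements of $GL_2^+(\RE)$. By (S1), the corresponding values of $\iota_\gamma$ all have the same semistable objects.

The object $L$ is semistable near $t=0$, hence along the whole path. Its central charge is a real affine function of $t$, so its phase at $t=1$ is $0$ or $-1$. This is the claim for $\tilde w^{-1}L$. For $\tilde wL$, start from $t=1$.

The case that occurs is determined by the sign of the polynomial on $A_0$. If $L\in\HH_J$, then $d_L$ is a non-negative combination of the $\al_s$, $s\in J$, and $d_L\circ w_J<0$ on $A_0$. Otherwise $d_L\circ w_J$ is positive at some point of the face fixed by $W_J$.

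b) Apply $\tilde w^{-1}$ to the truncation triangle of $\tilde wN$. By (a) we get an exact sequence $0\to M\to N\to Q\to0$ with $\tilde wM\in\HH[1]$ and $\tilde wQ=F_wN$. On the face fixed by $W_J$ the function $d_M$ is both $\ge0$ and $\le0$, so $M\in\HH_J$. Thus the left side occurs on the right. For any quotient $Q'$ of $N$ we have $d_{F_wN}\ge d_{F_wQ'}\ge d_{Q'}\circ w^{-1}$ on $\bar A_0$, the last inequality by (a).

c) By Lemma \ref{subreg}(b), $F_sN'\to N'$ is onto whenever $\Hom(N',\HH_s)=0$. This holds for $N'=F_sN=\tilde sQ$, because $\tilde s^{-1}\HH_s\subset\HH[-1]$.

d) If $\HH_s=0$ then $\epsilon_s$ is an isomorphism, so all $d_E$ are $s$-invariant. This contradicts Lemma \ref{subreg}(a). Next, a simple $L\notin\HH_s$ is a quotient of $\tilde sL\in\HH$, by the proof of (c). So $d_L\circ s\ge d_L$ on $A_0$, that is, $(\nabla d_L,\nabla\al_s)\le0$. For a nonzero non-negative combination $d_L$ of the $\al_s$, $s\in J$, this cannot hold for all $s\in J$.

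e) The first condition says that $\Hom(E,\Delta_JL[-j])=0$ for all simple $L$ and $j\ge1$. By (a), only $j=1$ and $L\in\HH_J$ matter, and $\Delta_J[-1]$ is an autoequivalence of $\HH_J$. Now apply (d).
\end{proof}

For $E\in\DD$ put $\Xi(E)=\{b\in B_{aff}\mid bE\in\DD^{\le0}\}$. This set is stable under left multiplication by $B^+$.

\begin{Lem}\label{meet}
If $b',b''\in\Xi(E)$ and $B_Jb'=B_Jb''$ for some $J\subsetneq S$, then $b',b''\in B_J^+b_0$ for some $b_0\in\Xi(E)$.
\end{Lem}

\begin{proof}
We use common multiples in $B_J^+$ \cite{BS}. Write $q'b'=q''b''$ with $q',q''\in B_J^+$, and put $E_1=q'b'E$. Call $q\in B_J^+$ admissible if $q^{-1}E_1\in\DD^{\le0}$. Left divisors of admissible elements are admissible. It suffices to show that the least common right multiple $q'\vee q''$ of two admissible elements is admissible; then we take $b_0=(q'\vee q'')^{-1}q'b'$.

We use induction on the length of $q'\vee q''$, for all $E_1$ at once. We may assume $q',q''\ne1$. If they have a common first letter, we cancel it. Otherwise they begin with $\tilde s\neq\tilde t$, and $\Delta=\Delta_{\{s,t\}}$ is admissible by Lemma \ref{conv}(e). The case of a common first letter now applies in turn to $q'\vee\Delta$, to $q''\vee\Delta$, and to $(q'\vee\Delta)\vee(q''\vee\Delta)=q'\vee q''$.
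\end{proof}

\subsection{Heights}
Let $\De$ be the Deligne complex. It is glued from copies of $\bar A_0$ indexed by $b\in B_{aff}$, and its simplices are the cosets $B_Jb$, $J\subsetneq S$. It is a connected simplicial complex \cite{vdL}. A vertex $B_{S\setminus s}b$ is said to have type $s$.

Let $\De(E)$ be the union of the chambers $b\in\Xi(E)$. For such $b$ put $N_b=H^0(bE)$, so that $N_{\tilde wb}=F_wN_b$. By Lemma \ref{conv}(b), $d_{N_b}$ and $d_{N_{\tilde sb}}$ agree on the wall $\al_s=0$. By Lemma \ref{meet}, the functions $d_{N_b}$ therefore glue to a \emph{height} $h:\De(E)\to\RE_{\ge0}$, affine on each simplex.

Only finitely many heights of vertices occur below any bound, since $\HH$ has finitely many simple objects. The zero set of $h$ is $\De(E[-1])$. Indeed, if $h$ vanishes on $B_Jb$ with $b\in\Xi(E)$, then $N_b\in\HH_J$, and so $N_{\Delta_Jb}=0$.

Let $\varphi$ be a simplex of $\De(E)$ on which $h$ has a constant value $c$. Let $\Lk^<(\varphi)$ and $\Lk^\le(\varphi)$ be the full subcomplexes of its link in $\De(E)$ on the vertices of height $<c$ and $\le c$.

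\begin{Lem}\label{link}
Assume that $\Lk^<(\varphi)$ is nonempty.

a) Both $\Lk^<(\varphi)$ and $\Lk^\le(\varphi)$ are connected.

b) If $v$ is a vertex of height $c$ in the link, then $\Lk^<(\varphi\cup v)$ is nonempty.
\end{Lem}

\begin{proof}
a) Let $\varphi$ be a coset of $B_J$. Let $V_J$ be the normal space to the corresponding face of $A_0$, with closed Weyl chamber $C_J$. The cone over the link is glued from copies of $C_J$ indexed by $b\in\varphi\cap\Xi(E)$. The function $h-c$ induces a function $g$ on this cone, linear on each chamber. We must show that $\{g<0\}$ and $\{g\le0\}\setminus\{0\}$ are connected.

For each such $b$ map $V_J$ to the cone by $a_b(w^{-1}x)=(\tilde wb,x)$, where $w\in W_J$ and $x\in C_J$. By Lemma \ref{conv}(b),
\begin{equation}\label{max}
g_b:=g\circ a_b=\max\{d_{N_b/M}-c\mid M\subset N_b,\ M\in\HH_J\}.
\end{equation}
This is a maximum of linear functions, so it is convex. For $s\in J$ and $\al_s(x)\ge0$ we have
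\begin{equation}\label{fold}
a_{\tilde sb}(x)=a_b(sx),\qquad g_{\tilde sb}(x)\le g_{\tilde sb}(sx).
\end{equation}
Indeed, $x\in w^{-1}C_J$ for some $w$ with $ws>w$, which gives the equality. The inequality follows from the surjection $F_wF_sF_sN_b\to F_wF_sN_b$.

By \eqref{fold} and convexity, a point of $a_{\tilde sb}(V_J)$ with $g<0$ is joined inside $\{g<0\}$ to a point of $a_b(V_J)$. By Lemma \ref{meet}, any two points of $\{g<0\}$ are thus joined to the image of a single convex set $\{g_{b_0}<0\}$. This proves the first claim.

For the second, fix a vertex $v$ of $\Lk^<(\varphi)$. Let $n_s\in V_J$ be the unit normal to the wall of $s$, with $\al_s(n_s)>0$. Call $s\in J$ \emph{isolated} if it commutes with all of $J$.

We first show that a vertex $v'\in\Lk^\le(\varphi)$ of isolated type $s$ is equal or adjacent to $v$. By Lemma \ref{meet}, $v$ and $v'$ lie in chambers $\tilde s^lqb_0$ and $\tilde s^mq'b_0$, with $b_0\in\Xi(E)$, $l,m\ge0$ and $q,q'\in B^+_{J\setminus s}$. If $v$ is not of type $s$, the chamber $\tilde s^mqb_0$ contains both. Otherwise put $c_j=g(\tilde s^jb_0,n_s)$, so that $c_l<0$ and $c_m\le0$. Convexity gives $c_j+c_{j+1}\ge0$, and \eqref{fold} gives $c_1\le c_2\le\cdots$. Hence $c_i+c_j\ge0$ for $i\ne j$. So $l=m$ and $v=v'$. In particular this settles the case $|J|=1$.

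Now let $|J|\ge2$. Given a nonzero point with $g\le0$, choose $b_0$ as in Lemma \ref{meet} for its chamber and a chamber containing $v$. By the first part, the convex cone $\{g_{b_0}\le0\}$ contains points with $g_{b_0}<0$, and these are joined to $v$. In particular it has interior points, so it stays connected when the origin is removed.

We descend to $b_0$ using \eqref{fold} as before. A step from $\tilde sb$ to $b$ can fail only if $x$ and $sx$ lie in different components of $\{g_{\tilde sb}\le0\}\setminus\{0\}$. In that case $\{g_{\tilde sb}\le0\}$ is the line $\RE n_s$, and so $g_{\tilde sb}\ge0$ everywhere. All the linear functions in \eqref{max} for $\tilde sb$ then vanish on $n_s$. Hence so does $d_L$ for every composition factor $L$ of each $M$ occurring there. By Lemma \ref{conv}(d), such a $d_L$ is a multiple of some $\al_t$, where $t\in J\setminus s$ commutes with $s$.

Thus $g_{\tilde sb}$ is linear on the intersection of the walls of all $t\in J\setminus s$ commuting with $s$. Being non-negative, it vanishes there. So this intersection is the line $\RE n_s$, which means that $s$ is isolated. Our point then lies on the ray of a vertex of isolated type, and we have already joined such vertices to $v$.

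b) We use descending induction on $\dim\varphi$. By (a) there is a path $v_0,v_1,\dots,v_m=v$ in the link with $h(v_0)<c$ and $h(v_i)=c$ for $i>0$. The claim holds for $v_1$. If it holds for $v_i$, then by induction $\Lk^<(\varphi\cup v_i\cup v_{i+1})$ is nonempty. So it holds for $v_{i+1}$.
\end{proof}

\begin{Lem}\label{conn}
Any two vertices of $\De(E)$ are joined by a path in $\De(E)$.
\end{Lem}

\begin{proof}
They are joined in $\De(E[n])$ for large $n$. So it suffices to show, for every $E$, that an edge path in $\De(E)$ with ends of height $0$ can be replaced by a path of height $0$.

Suppose the maximal height on the path is $c>0$. Let $v$ be the first vertex of height $c$, with predecessor $v'$ and successor $v''$. Then $v'\in\Lk^<(v)$. By Lemma \ref{link}(b), $v''$ is equal or adjacent to a vertex of $\Lk^<(v)$. By Lemma \ref{link}(a) we can bypass $v$ through $\Lk^<(v)$. This lowers the number of vertices of height $c$. The process terminates, because only finitely many heights lie below $c$.
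\end{proof}

\subsection{Proof of Proposition \ref{pos}}
Let $E$ be the sum of the simple objects of $\HH$. Then $\Xi=\Xi(E)$ is the set of right $t$-exact braids. By Lemmas \ref{conn} and \ref{meet}, each element of $\Xi$ is reached from $1$ by steps $b\mapsto\tilde s^{\pm1}b$ inside $\Xi$. So it suffices to show that $q\in B^+$ and $\tilde s^{-1}q\in\Xi$ imply $\tilde s^{-1}q\in B^+$.

We use induction on the length of $q$. The case $q=1$ does not occur, since $\HH_s\ne0$. Write $q=\tilde tq'$ with $q'\in B^+$; we may assume $t\ne s$. By Lemma \ref{conv}(e), $H^0(qE)$ has no nonzero quotient in $\HH_s$ or in $\HH_t$.

If $\g\ne\mathfrak{sl}_2$, then $\{s,t\}\ne S$, and the same lemma gives $\Delta^{-1}q\in\Xi$ for $\Delta=\Delta_{\{s,t\}}$. By the induction hypothesis we can remove the letters of $\tilde t^{-1}\Delta$ from $q'$ one at a time, staying in $B^+$. So $q\in\Delta B^+\subset\tilde sB^+$.

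If $\g=\mathfrak{sl}_2$, then $\gamma$ is constant and $\DD$ is obtained from $\CC$ by extension of scalars. There are two simple objects, one in $\HH_s$ and one in $\HH_t$. So $H^0(qE)=0$, and $q(\A)\subset\CC^{<0}$. By \eqref{semi} the same holds at a regular arc, which contradicts (D). \qed

\section{End of proof of Theorem \ref{thm1}}\label{secend}

We keep the subregular arc $\gamma$. We prove (2) simultaneously for $\iota$ and for $\iota_\gamma$, writing $\iota'$ for either map. Let $\Sigma$ be the space of stability conditions on the respective category whose central charge is $E\mapsto d_E(z)$ for some $z\in\h^*$. By Lemma \ref{subreg}(a), $z$ is a linear function of the central charge. Hence $\Sigma$ is a closed submanifold, and $\Sigma\to\h^*$ is a local homeomorphism. In particular $\iota':\hun\to\Sigma$ is a local homeomorphism.

Suppose $\iota'(\tilde z)=\iota'(\tilde z')$. Then $\tilde z'=b\tilde z$ for a pure braid $b$, and $\iota'\circ b=\iota'$ by (S1). Evaluating on $\tilde A_0$, we see that $b$ is $t$-exact. By Theorem \ref{thm2} or Proposition \ref{pos}, both $b$ and $b^{-1}$ are positive, so $b=1$. Thus $\iota'$ is an open embedding into $\Sigma$.

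Let $\sigma\in\Sigma$ lie in the closure of the image, over a point $z$. Choose a neighborhood $\tilde U\subset\Sigma$ of $\sigma$ which maps homeomorphically onto a ball $U$. The set $U\cap\hreg$ is connected. So by (S1) the image of $\iota'$ contains the whole part of $\tilde U$ above it. Inverting $\iota'$ gives a section of the universal covering over $U\cap\hreg$. If $z$ lay on a coroot hyperplane, the equation of that hyperplane would have a single-valued logarithm on $U\cap\hreg$, which is impossible. So $z$ is regular and $\sigma$ is in the image. Hence the image is a connected component of $\Sigma$, and (2) is proved.

For (3), let $\sigma\in\Stab^\circ(\CC)$. By Lemma \ref{reg}, $\theta_0\ne0$, so we can put $z=\theta_2/\theta_0\in\h^*$. By Lemma \ref{subreg}(a), the central charge of $\sigma_\gamma$ is $E\mapsto\theta_0\,d_E(z)$. Use the action of $\Ce$ on stability conditions, and the logarithm of Lemma \ref{reg}, to divide this central charge by $\theta_0$. We get a continuous $B_{aff}$-equivariant map
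$$\psi:\Stab^\circ(\CC)\to\Sigma\subset\Stab(\CC_\gamma),\qquad \psi\circ\iota=\iota_\gamma .$$
The source is connected, so $\psi$ lands in the component $\iota_\gamma(\hun)$. In particular $z\in\hreg$. Put $\varrho=\iota_\gamma^{-1}\circ\psi$. This map is equivariant, lifts $\theta_2/\theta_0$, and satisfies $\varrho\circ\iota=\mathrm{id}$. It is a holomorphic submersion, because $\theta_0$ and $\theta_2\in\h^*$ are part of a system of local coordinates on $\Stab^\circ(\CC)$. \qed

\end{document}
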